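\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Hd}{\mathcal H^2}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\dod}{\partial_D\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

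\title[John domains and traces for Mumford--Shah minimisers]{John domains and finitely many traces for Mumford--Shah minimisers in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the complement of the singular set of Mumford--Shah minimisers in dimension three. We prove that in every small ball it is covered by a bounded number of John domains, on each of which the oscillation of the minimiser is controlled by the square root of the radius. In particular a minimiser has a bounded number of limit values at \emph{every} point, which settles in dimension three the finiteness part of a question of De Giorgi. These properties were known in the plane. We obtain them for quasi-minimisers and up to a Dirichlet boundary of class $C^1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that, in dimension three, the complement of the singular set of a minimiser of the Mumford--Shah functional \cite{MS} is locally a finite union of John domains. Given a bounded open set $\Omega\subset\R^3$ and $g\in L^\infty(\Omega)$, let $u$ minimise
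\begin{equation}\label{MS}\tag{MS}
u\mapsto\int_\Omega|\nabla u|^2\dx+\Hd(J_u)+\int_\Omega|u-g|^2\dx
\end{equation}
in $SBV(\Omega)$, and let $K$ be the support of $\Hd\llcorner J_u$. We show that there is an absolute constant $\Lambda$ such that, for every $x\in\Omega$ and every small $r$, one can find $\Lambda$-John domains $G_1,\dots,G_m$, with $m\le\Lambda$, satisfying
\begin{equation}\label{eq:intro}
B_r(x)\sm K\subset\bigcup_{i=1}^mG_i\subset B_{2r}(x)\sm K\,,\qquad\osc_{G_i}u\le\Lambda\sqrt r\,.
\end{equation}
It follows that $u$ has at most $\Lambda$ limit values (or \emph{traces}) at each point of $K$, that the components of $\Omega\sm K$ have no cusps or thin tentacles, and that $u$ is $1/2$-H\"older continuous up to $K$ along connected subsets of $\Omega\sm K$. The same holds for the Dirichlet problem of antiplane brittle fracture, up to the Dirichlet boundary. These are the main results, Theorem~\ref{teo:main} and Corollary~\ref{cor:main}.

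In the plane, the John property is due to Bonnet and David \cite{BD} for global minimisers and to David \cite{David} in the local setting. The question of the number of limit values goes back to De Giorgi \cite{DG}, and Labourie and Lemenant \cite{LL} showed that in the plane there are at most three. More recently, accessibility of the crack was obtained for planar Griffith almost-minimisers by Labourie, Lamberti and Lemenant \cite{LLL}, and a proof of the interior regularity assertion of the planar Mumford--Shah conjecture appeared in the preprint \cite{OAI}.

In higher dimension $K$ is Ahlfors regular \cite{DGCL,AFP} and uniformly rectifiable \cite{DS96}. It is a $C^{1,\alpha}$ hypersurface outside a closed set of smaller dimension \cite{AFP97,Rigot}, and $\nabla u$ has higher integrability \cite{DPF}. In dimension three, $K$ is also understood where it is close to a minimal cone \cite{Lem}. None of these results describes $u$ near an arbitrary singular point, and to our knowledge even the finiteness of the set of limit values was open. For purely geometric problems more is known: David and Semmes \cite{DS98} proved the John property for quasiminimal surfaces separating two phases, and optimal partitions are locally finite by the work of Congedo, Massari and Tamanini \cite{MT,TC}.

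Our treatment of the boundary datum uses the mechanism by which Chambolle and Crismale \cite{CC} reach the Dirichlet boundary for the Griffith energy, following \cite{DGCL,BG}. A function that is close to a rigid motion outside a small set is replaced by one without jump. If the region meets the set where the displacement is prescribed, the rigid motion is necessarily small, so the replacement can keep the prescribed value. In \cite{CC} this leads to a density lower bound. We use the scalar form of this replacement together with the density lower bound, and we apply it to \emph{competitors}: each ball of radius $r$ centred on $K$ in which a competitor is almost constant yields a gain of order $r^2$ (Lemma~\ref{le:clear}).

Most of our competitors are obtained by prescribing a constant value on a thin set $E$. This costs the area of the part of $\partial^*E$ outside $K$. The gain comes from \emph{windows}, namely balls in which $K$ is flat and $u$ is almost constant on either side (Proposition~\ref{prop:flat}). We gain from a window if both its sides lie in $E$, or if one side lies in $E$ and the value on the other side matches the prescribed constant. In the plane a thin channel can be isolated by two short cuts and merged with a neighbour. In space a thin tube may have a new neighbour at every step, and these neighbours may be thin in turn.

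The key point is therefore to show first that $u$ takes few values (Proposition~\ref{prop:few}): at unit scale, the range of $u$ is covered by $N$ unit intervals, except on a set whose volume decays faster than any power of $N$. As in the elimination lemmas for partitions \cite{MT,TC}, we order the sets $\{k\le u<k+1\}$ by volume. We then use two thresholds $N\le M$. The contacts of the sets of rank above $M$ with those of rank above $N$ are estimated by merging all these sets. Their contacts with the first $N$ sets are estimated by averaging over the prescribed constant. In dimension three the two bounds together improve any decay exponent by $1/4$. Once this is known, the same averaging excludes long thin regions (Proposition~\ref{prop:escape}), and \eqref{eq:intro} follows by a chain of Campanato estimates.

Let us also say what is not proved. We do not obtain the optimal number of traces, which the tetrahedral cone suggests to be four. The improvement of the exponent fails in dimension four and higher (Remark~\ref{rem:dim}). Finally, the averaging uses that $u$ is scalar, so the result does not cover the vectorial Griffith energy.

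\section{Notation and preliminaries}

We denote by $|E|$ the Lebesgue measure of $E\subset\R^3$, by $\chi_E$ its indicator function and by $\partial^*E$ its essential boundary. The open ball with centre $x$ and radius $r$ is $B_r(x)$, and $B_r:=B_r(0)$. For a ball $B$ we write $r(B)$ for its radius and $\lambda B$ for the concentric ball of radius $\lambda r(B)$. The integer part of $t$ is $\lfloor t\rfloor$.

A bounded open set $G$ is a \emph{$\Lambda$-John domain} with centre $z\in G$ if every $y\in G$ is joined to $z$ by a curve $\zeta\colon[0,\ell]\to G$, parametrised by arc length, with $\zeta(0)=y$ and $\dist(\zeta(t),\partial G)\ge t/\Lambda$ for all $t$.

\medskip
\paragraph{\bf Function spaces.}
We refer to \cite{AFP} for $SBV$ functions and sets of finite perimeter. Besides the coarea formula, the Poincar\'e inequality and the relative isoperimetric inequality, we use the following facts.
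\begin{itemize}
\item[(F1)] If $K$ is relatively closed in a ball $B$ and $\Hd(K)<\infty$, every bounded $v\in W^{1,1}(B\sm K)$ belongs to $SBV(B)$, and $\Hd(J_v\sm K)=0$ \cite[Proposition~4.4]{AFP}.
\item[(F2)] Given countably many disjoint sets of finite perimeter, $\Hd$-a.e.\ point lies in at most two of their essential boundaries. If the sets cover almost all of a ball $B$ and the sum of their perimeters in $B$ is finite, then $\Hd$-a.e.\ point of $B$ lies in one of the essential boundaries or has density one for one of the sets \cite[Theorems~3.61 and~4.17]{AFP}.
\end{itemize}

\medskip
\paragraph{\bf Quasi-minimisers.}
Let $\Omega\subset\Omega'\subset\R^3$ be bounded open sets. We assume that $\dod:=\Omega'\cap\partial\Omega$ is of class $C^1$, with $\Omega$ locally on one side of it, and we set $D:=\Omega'\sm\Omega$. The case $\Omega'=\Omega$, $D=\emptyset$ is allowed. For a ball $B$ let
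\begin{align*}
F(u,B)&:=\int_B|\nabla u|^2\dx+\Hd(J_u\cap B)\,,\\
\Dev(u,B)&:=F(u,B)-\inf\big\{F(v,B)\colon v\in SBV(B),\ \{v\ne u\}\Subset B,\ v=0\text{ a.e.\ in }D\cap B\big\}\,.
\end{align*}

\begin{definition}\label{def:qm}
A function $u\in SBV(\Omega')\cap L^\infty(\Omega')$ with finite energy and $u=0$ a.e.\ in $D$ is a \emph{quasi-minimiser} if there are $\omega>0$ and $\alpha\in(0,1)$ such that $\Dev(u,B_r(x))\le\omega r^{2+\alpha}$ for all $B_r(x)\subset\Omega'$ with $r\le1$. Its \emph{singular set} $K$ is the support of $\Hd\llcorner J_u$ in $\Omega'$.
\end{definition}

Minimisers of \eqref{MS} are quasi-minimisers, with $\Omega'=\Omega$. If $u_0\in W^{1,\infty}(\R^3)$ and $u$ is a bounded solution to the Dirichlet problem
\begin{equation}\label{eq:Dir}
\min\Big\{\int_{\Omega'}|\nabla u|^2\dx+\Hd(J_u)\colon u\in SBV(\Omega'),\ u=u_0\text{ a.e.\ in }D\Big\}\,,
\end{equation}
then $u-u_0$ is a quasi-minimiser (see \cite{BG}, and cf.\ \cite[Proposition~5.2]{CC}).

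The only regularity theorem for $K$ that we need is the density lower bound. In the interior it is due to De Giorgi, Carriero and Leaci \cite{DGCL}. Up to the boundary it is \cite[Theorem~3.4]{BG}, the scalar counterpart of \cite[Theorem~5.6]{CC}.

\begin{theorem}\label{teo:dlb}
Let $u$ be a quasi-minimiser. Then $\Hd(K\triangle J_u)=0$, and for every compact set $H\subset\Omega'$ there are $\theta_0\in(0,1)$ and $\varrho_0>0$ such that
\[
\Hd(K\cap B_r(x))\ge\theta_0r^2\qquad\text{for all }x\in K\cap H,\ r\le\varrho_0\,.
\]
For minimisers of \eqref{MS} one can take for $\theta_0$ an absolute constant \cite[Theorem~7.21]{AFP}.
\end{theorem}

\paragraph{\bf A scale invariant class.}
From now on $\theta_0\in(0,1)$ is fixed. Unless otherwise stated, all constants depend only on $\theta_0$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\begin{definition}\label{def:class}
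For $h\in(0,1]$, $\M(h)$ is the class of triples $(u,K,D)$ such that:
\begin{itemize}
\item[1.] either $D=\emptyset$ or, up to a rotation, $D=\{x\in B_1\colon x_3\le l(x_1,x_2)\}$ with $l\colon\R^2\to\R$ and $\mathrm{Lip}(l)\le1$;
\item[2.] $u\in SBV(B_1)\cap L^\infty(B_1)$, $F(u,B_1)<\infty$, $u=0$ a.e.\ in $D$, $K$ is relatively closed in $B_1$, and $\Hd(K\triangle J_u)=0$;
\item[3.] $\Dev(u,B_r(x))\le hr^2$ for every $B_r(x)\subset B_1$;
\item[4.] $\Hd(K\cap B_r(x))\ge\theta_0r^2$ for every $B_r(x)\subset B_1$ with $x\in K$.
\end{itemize}
We write simply $u\in\M(h)$, and we set $d(y):=\dist(y,K)$.
\end{definition}

If $u\in\M(h)$ and $B_r(x)\subset B_1$, the rescaled function $r^{-1/2}u(x+r\,\cdot)$ belongs to $\M(h)$. No estimate below depends on $\|u\|_\infty$.

We record some elementary properties of $u\in\M(h)$. Comparing with $u\chi_{B_1\sm B_t(x)}$ and letting $t\uparrow r$, we get
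\begin{equation}\label{eq:upper}
\int_{B_r(x)}|\nabla u|^2\dx+\Hd(K\cap B_r(x))\le(4\pi+1)r^2\qquad\text{if }B_r(x)\subset B_1\,.
\end{equation}
Suppose that $B_{2r}(x)\subset B_1$ and $t\le r/4$. By \eqref{eq:upper} and property 4, a $t$-separated subset of $K\cap B_{3r/2}(x)$ has at most $Cr^2/t^2$ points. Hence
\begin{equation}\label{eq:mink}
|\{d\le t\}\cap B_r(x)|\le Ctr^2\qquad\text{if }B_{2r}(x)\subset B_1,\ t>0\,,
\end{equation}
the case $t>r/4$ being trivial. We have $u\in H^1(B_1\sm K)$. By \eqref{eq:upper} and the Morrey--Campanato theorem, $u$ has a continuous representative in $B_1\sm K$, which we always use, and
\begin{equation}\label{eq:holder}
\osc_{B_r(y)}u\le C\sqrt r\qquad\text{if }B_{2r}(y)\subset B_1\sm K\,.
\end{equation}
Level sets of $u$ are understood as subsets of $B_1\sm K$. Finally, by property 4 the set $K$ does not meet the interior of $D$. So for $y\in D$, writing $y=(y',y_3)$,
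\begin{equation}\label{eq:cone}
\{z\in B_1\colon z_3<y_3-|z'-y'|\}\subset D\sm K\,,\qquad|D\cap B_r(y)|\ge\tfrac12r^3\quad\text{if }B_r(y)\subset B_1\,.
\end{equation}
In particular $u=0$ at every point of $D\sm K$.

\section{Removing the jump of almost constant functions keeping the Dirichlet condition}

In this section we quantify the energy gained in a ball where a competitor is almost constant. We then deduce that, at a scale bounded from below, most of $K$ is flat and separates two different values of $u$.

Given $u\in\M(h)$, we call $v\in SBV(B_1)\cap L^\infty(B_1)$ a \emph{competitor} if
\[
\{v\ne u\}\Subset B_1\,,\qquad v=0\text{ a.e.\ in }D\,,\qquad|\nabla v|\le|\nabla u|\text{ a.e.\ in }B_1\,.
\]
For a constant $\eps_0\in(0,1)$, fixed in the next lemma, we say that $v$ is \emph{almost constant} in $B_r(x)$ if
\begin{equation}\label{eq:ac}
\big|\{|v-b|>\eps_0\sqrt r\}\cap B_r(x)\big|\le\eps_0r^3\qquad\text{for some }b\in\R\,.
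\end{equation}
The treatment of $D$ in the proof is the one used in \cite[Theorem~3.1]{CC} for the cubes that meet the Dirichlet region.

\begin{lemma}\label{le:clear}
There is $\eps_0\in(0,1)$ with the following property. Let $u\in\M(h)$ and let $v$ be a competitor. Let $B_{r_i}(x_i)\subset B_1$ be a countable, possibly empty, family of disjoint balls with $x_i\in K$, in each of which $v$ is almost constant. Then
\begin{equation}\label{eq:clear}
\int_{B_1}\big(|\nabla u|^2-|\nabla v|^2\big)\dx+\frac{\theta_0}8\sum_ir_i^2\le\Hd(J_v\sm K)+h\,.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the family is finite. Let $B=B_r(x)$ be one of the balls, let $b$ be as in \eqref{eq:ac}, and let $X$ be the exceptional set in \eqref{eq:ac}.

If $D$ meets $\frac78B$, then $|D\cap B|\ge2^{-10}r^3$ by \eqref{eq:cone}. For $\eps_0<2^{-10}$ the set $D\cap B\sm X$ then has positive measure, so $|b|\le\eps_0\sqrt r$. In this case we replace $b$ by $0$. In both cases
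\[
|v-b|\le2\eps_0\sqrt r\quad\text{in }B\sm X\,.
\]
Take $\psi\in C_c^1(\frac78B)$ with $0\le\psi\le2\eps_0\sqrt r$, $\psi=2\eps_0\sqrt r$ in $\frac34B$, and $|\nabla\psi|\le C\eps_0r^{-1/2}$. Set
\[
\widehat v:=b+(v-b-\psi)^+-(b-v-\psi)^+\,.
\]
Then $\widehat v=v$ where $\psi=0$, $\widehat v=0$ a.e.\ in $D$, and $\widehat v=b$ in $\frac34B\sm X$. Moreover $\Hd(J_{\widehat v}\sm J_v)=0$ and $|\nabla\widehat v|\le|\nabla v|+|\nabla\psi|$. By Fubini's theorem there is $t\in(r/2,3r/4)$ such that the traces of $\widehat v$ on $\partial B_t(x)$ equal $b$ outside a set of area at most $4\eps_0r^2$. Let $\widetilde v:=b$ in $B_t(x)$ and $\widetilde v:=\widehat v$ elsewhere. Then $\widetilde v$ has no jump in $\frac12B$, it vanishes a.e.\ in $D$, and by \eqref{eq:upper}
\[
\int_B|\nabla\widetilde v|^2\dx+\Hd(J_{\widetilde v}\sm J_v)\le\int_B|\nabla v|^2\dx+C\eps_0r^2\,.
\]

We perform this modification in every ball and still call the result $\widetilde v$. Since $\Hd(K\cap B_{r_i/2}(x_i))\ge\theta_0r_i^2/4$, we have
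\[
F(\widetilde v,B_1)\le\int_{B_1}|\nabla v|^2\dx+\Hd(K)+\Hd(J_v\sm K)-\Big(\frac{\theta_0}4-C\eps_0\Big)\sum_ir_i^2\,.
\]
We fix $\eps_0$ so that $C\eps_0\le\theta_0/8$, and conclude from $F(u,B_1)\le F(\widetilde v,B_1)+h$.
\end{proof}

\begin{remark}\label{rem:nonconst}
If $h<\theta_0/8$, then $u\in\M(h)$ is not almost constant in any ball $B_r(x)\subset B_1$ with $x\in K$. To see this, rescale $B_r(x)$ to $B_1$ and apply \eqref{eq:clear} with $v=u$.
\end{remark}

\begin{definition}\label{def:window}
Let $\eps\in(0,1/8)$. A ball $W=B_w(x)\subset B_1$ with $x\in K$ is an \emph{$\eps$-window} if there are a unit vector $\nu$ and $a^+,a^-\in\R$ such that the two \emph{sides}
\[
W^\pm:=\{y\in W\colon\pm(y-x)\cdot\nu>\eps w\}
\]
satisfy
\[
K\cap W^\pm=\emptyset\,,\qquad|u-a^\pm|\le\eps\sqrt w\ \text{ in }W^\pm\,,\qquad d\le2\eps w\ \text{ in }W\sm(W^+\cup W^-)\,.
\]
\end{definition}

Notice that
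\begin{equation}\label{eq:slab}
|W\sm(W^+\cup W^-)|\le2\pi\eps w^3\,.
\end{equation}
If $\eps\le\eps_0/8$ and $h<\theta_0/8$, Remark~\ref{rem:nonconst} and \eqref{eq:slab} give $|a^+-a^-|>\frac34\eps_0\sqrt w$. Hence in this case
\begin{equation}\label{eq:jump}
|u(y)-u(z)|\ge\tfrac12\eps_0\sqrt w\qquad\text{for all }y\in W^+,\ z\in W^-\,.
\end{equation}

In the interior, statements like the next one are a known consequence of uniform rectifiability \cite{DS96,David}. We give a direct proof, which also covers the Dirichlet boundary. Limits are taken up to one constant in each component, as in Bonnet \cite{Bonnet}.

\begin{proposition}\label{prop:flat}
For every $\eps\in(0,1/8)$ there are $h_\eps,s_\eps>0$ with the following property. For every $u\in\M(h_\eps)$ there are $s\in[s_\eps,\eps]$ and a Borel set $Z$ with $|Z|\le\eps s$ such that
\begin{equation}\label{eq:flat}
y\in B_{1/2}\sm Z,\quad x\in K\cap B_s(y)\qquad\Longrightarrow\qquad B_{8s}(x)\text{ is an $\eps$-window}\,.
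\end{equation}
\end{proposition}

\begin{proof}
Assume by contradiction that there are $(u_j,K_j,D_j)\in\M(1/j)$ for which the conclusion fails for every $s\in[1/j,\eps]$.

\smallskip
\paragraph{\bf Step 1. The limit.}
Up to a subsequence, $\Hd\llcorner K_j$ converges weakly$^*$ in $B_1$ to a measure $\mu$. Let $K$ be its support. By property 4 and \eqref{eq:upper}, $K_j\to K$ locally in $B_1$ in the Hausdorff sense, and $\theta_0r^2\le\mu(B_r(x))\le Cr^2$ whenever $x\in K$ and $B_r(x)\subset B_1$. By \cite[Theorem~2.56]{AFP}, $\mu$ is comparable to $\Hd\llcorner K$. Thus
\begin{equation}\label{eq:ARlim}
\Hd(K)<\infty\,,\qquad\Hd(K\cap B_r(x))\ge cr^2\quad\text{if }x\in K,\ B_r(x)\subset B_1\,.
\end{equation}
Let $U_i$ be the connected components of $B_1\sm K$. By \eqref{eq:holder} and \eqref{eq:upper}, up to a further subsequence there are constants $b_{ij}$ and a function $v$ on $B_1\sm K$ such that $u_j-b_{ij}\to v$ locally uniformly in $U_i$, for every $i$. The function $v$ satisfies \eqref{eq:holder}, and $\nabla v\in L^2(B_1\sm K;\R^3)$.

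\smallskip
\paragraph{\bf Step 2. The set $K$ is rectifiable.}
By (F1), the functions $\chi_{U_i}$ and the truncations $v^k:=\max\{-k,\min\{v,k\}\}$, $k\in\N$, belong to $SBV(B_1)$. By (F2), the sum of the perimeters of the $U_i$ in $B_1$ is at most $2\Hd(K)$. The set
\[
\Sigma:=K\cap\Big(\bigcup_i\partial^*U_i\cup\bigcup_kJ_{v^k}\Big)
\]
is countably $\Hd$-rectifiable. Suppose that $\Hd(K\sm\Sigma)>0$. By (F2) and the standard density theorems, there is $x\in K\sm\Sigma$ at which some $U_i$ has density one and
\[
\Hd(\Sigma\cap B_r(x))+\int_{B_r(x)}|\nabla v|^2\dx=o(r^2)\qquad\text{as }r\to0\,.
\]
Let $m_r$ be a median of $v$ in $B_r(x)$, and let $f_r$ be the truncation of $v-m_r$ at the levels $\pm\sqrt r$. The Poincar\'e inequality in $BV$ gives
\[
\int_{B_r(x)}|f_r|\dx\le Cr\Big(\int_{B_r(x)}|\nabla v|\dx+2\sqrt r\,\Hd(\Sigma\cap B_r(x))\Big)=o(r^{7/2})\,.
\]
So we can fix a small $r$ with
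\[
|B_r(x)\sm U_i|+\big|\{|v-m_r|\ge\eps_0\sqrt r\}\cap B_r(x)\big|<\eps_0r^3\,.
\]
Choose $x_j\in K_j$ with $x_j\to x$. For $j$ large, $u_j$ is almost constant in $B_r(x_j)$, with $b=b_{ij}+m_r$. This contradicts Remark~\ref{rem:nonconst}.

\smallskip
\paragraph{\bf Step 3. Conclusion.}
Let $A_s$ be the set of points $x\in K$ with $B_{20s}(x)\Subset B_1$ for which there is a plane $P\ni x$ such that:
\begin{itemize}
\item[(a)] every point of $K\cap B_{20s}(x)$ is within distance $\eps s$ of $P$, and every point of $P\cap B_{20s}(x)$ is within distance $\eps s$ of $K$;
\item[(b)] the oscillation of $v$ is at most $\eps\sqrt s$ on each of the two components of $\{y\in\overline B_{12s}(x)\colon\dist(y,P)\ge2\eps s\}$.
\end{itemize}
We claim that $\Hd$-a.e.\ $x\in K$ belongs to $A_s$ for all small $s$. By Step 2, $K$ has an approximate tangent plane at $\Hd$-a.e.\ $x$, and together with \eqref{eq:ARlim} this gives (a). Moreover $\int_{B_r(x)}|\nabla v|^2\dx=o(r^2)$ at $\Hd$-a.e.\ $x$. On the two rescaled convex sets in (b), the functions $s^{-1/2}v(x+s\,\cdot)$ are then equicontinuous by \eqref{eq:holder}, and their gradients tend to $0$ in $L^2$. So their oscillations tend to $0$, which gives (b).

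By dominated convergence, the sets $N_s:=\{z\in K\colon\dist(z,A_s)\ge s\}$ satisfy $\Hd(N_s)\to0$ as $s\to0$. Let
\[
N'_s:=\{z\in K\cap B_{3/4}\colon\dist(z,A_s)\ge2s\}\,,\qquad Z:=\{y\colon\dist(y,N'_s)<2s\}\,.
\]
For $z\in N'_s$ we have $K\cap B_s(z)\subset N_s$. By \eqref{eq:ARlim}, a $2s$-separated subset of $N'_s$ has at most $Cs^{-2}\Hd(N_s)$ points. Hence $|Z|\le Cs\,\Hd(N_s)$. We fix $s<\min\{\eps,1/40\}$ such that $|Z|\le\eps s$, and a finite set $A'\subset A_s$ such that every point of $A_s$ is within distance $s$ of $A'$.

Let $y\in B_{1/2}\sm Z$ and $x'\in K_j\cap B_s(y)$. In what follows $j$ is large, independently of $y$ and $x'$; this is possible because $A'$ is finite. There is $z\in K$ with $|z-x'|<s$. Since $y\notin Z$, we have $z\notin N'_s$. So there is $x\in A'$ with $|x-x'|<4s$, and $W:=B_{8s}(x')\subset B_{12s}(x)$. Let $P$ be the plane associated with $x$, and let $\nu$ be its normal.

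The set $K_j\cap\overline B_{12s}(x)$, and in particular $x'$, lies within distance $2\eps s$ of $P$. Hence the sides $W^\pm$ lie at distance more than $6\eps s$ from $P$ and do not meet $K_j$. By (b) and uniform convergence, $u_j$ has oscillation at most $2\eps\sqrt s\le\eps\sqrt{8s}$ on each side. The remaining points of $W$ are within distance $10\eps s$ of $P\cap B_{12s}(x)$, hence within distance $12\eps s$ of $K_j$. So $W$ is an $\eps$-window for $u_j$. Thus \eqref{eq:flat} holds for $u_j$ with this $s$, which is a contradiction for $j\ge1/s$.
\end{proof}

\section{Distribution of the values of a quasi-minimiser}

The goal of this section is Proposition~\ref{prop:few}. We first count the windows along the boundary of a set on which a constant value may be prescribed.

Let $u\in\M(h)$. We call a set $E\Subset B_1$ \emph{free} if it has finite perimeter and $|E\cap D|=0$. Its \emph{cost} is
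\[
\gamma(E):=\Hd(\partial^*E\sm K)\,.
\]
For a free set $E$ and $b\in\R$, the function
\begin{equation}\label{eq:reset}
v:=b\chi_E+u\chi_{B_1\sm E}\quad\text{is a competitor, and}\quad\Hd(J_v\sm K)\le\gamma(E)\,.
\end{equation}
A ball $B$ is \emph{balanced} for $E$ if $10B\subset B_1$ and $|E\cap B|=\frac12|B|$. A balanced ball is \emph{good} for $E$ if
\[
\Hd\big((\partial^*E\sm K)\cap4B\big)\le\eta\,r(B)^2\,,
\]
and \emph{bad} otherwise. The constant $\eta$ is fixed in the next lemma.

\begin{lemma}\label{le:window}
There are $\eps_1\in(0,\eps_0/8]$, $\eta>0$ and $h_1\in(0,\theta_0/8)$ with the following property. Let $u\in\M(h_1)$ and let $B$ be good for a free set $E$. Then
\begin{equation}\label{eq:goodarea}
\Hd(\partial^*E\cap K\cap B)\ge c\,r(B)^2\,,
\end{equation}
and there is an $\eps_1$-window $W\subset2B$, of radius $w\ge\eta\,r(B)$, such that
\begin{equation}\label{eq:side}
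|W^+\sm E|\le\eps_1w^3\,.
\end{equation}
\end{lemma}

\begin{proof}
For $\eta$ small, \eqref{eq:goodarea} follows from the relative isoperimetric inequality. For the second assertion we rescale $4B$ to $B_1$. Then $B=B_{1/4}$ and $\Hd(\partial^*E\cap B_1\sm K)\le\eta$. We choose $\eps_1$ first, then $h_1\le h_{\eps_1}$, and then $\eta$ small in terms of $\eps_1$ and $s_{\eps_1}$. Let $s$ and $Z$ be given by Proposition~\ref{prop:flat} with $\eps=\eps_1$, and set
\[
f(y):=\frac{|E\cap B_s(y)|}{|B_s|}\,,\qquad A:=\Big\{y\in B\colon\frac14\le f(y)\le\frac34\Big\}\,.
\]

We claim that $|A|\ge c_0s$ for an absolute constant $c_0>0$. The mean value of $f$ in $B$ is $\frac12+O(s)$, so it lies in $[\frac25,\frac35]$ if $\eps_1$ is small. Hence both $\{f\le\frac34\}$ and $\{f\ge\frac14\}$ fill at least one fifth of $B$. If $|A|\ge|B|/10$, the claim holds. Otherwise both $\{f<\frac14\}$ and $\{f>\frac34\}$ fill at least one tenth of $B$. The Poincar\'e inequality for the truncation of $f$ at the levels $\frac14$ and $\frac34$ then gives $c\le\int_A|\nabla f|\dx\le C|A|/s$, with absolute constants. This proves the claim.

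We take $\eps_1<c_0$, so that there is $y\in A\sm Z$. The relative isoperimetric inequality gives $\Hd(\partial^*E\cap B_s(y))\ge cs^2>\eta$. Hence there is $x\in K\cap B_s(y)$. By \eqref{eq:flat}, $W:=B_{8s}(x)$ is an $\eps_1$-window. It contains $B_s(y)$, it lies in $2B$, and its radius is $w=8s\ge\eta$.

The sides $W^\pm$ are convex and do not meet $K$. The relative isoperimetric inequality in each side gives
\[
\min\{|W^\pm\cap E|,|W^\pm\sm E|\}\le C\eta^{3/2}\le\eps_1w^3\,.
\]
If $|W^\pm\cap E|\le\eps_1w^3$ for both signs, then \eqref{eq:slab} gives $|E\cap B_s(y)|\le9\eps_1(8s)^3$. For $\eps_1$ small this contradicts $f(y)\ge\frac14$. So \eqref{eq:side} holds, possibly after changing $\nu$ into $-\nu$.
\end{proof}

For every good ball $B$ we fix a window $W_B$ as in Lemma~\ref{le:window}. We denote its radius by $w_B$, and by $a_B$ the value $a^-$ associated with $W_B^-$. A ball that is good for two different sets is regarded as two different balls.

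\begin{lemma}\label{le:count}
Let $u\in\M(h)$ with $h\le h_1$. Let $E_1,\dots,E_p$ be disjoint free sets contained in a free set $E$. For each $k$ let $\G_k$ be a family of disjoint balls that are good for $E_k$, and let $\G:=\bigcup_k\G_k$. Then
\begin{subequations}
\begin{align}
r(B)^2&\le C\big(\gamma(E)+h\big)\qquad\text{for every }B\in\G\,,\label{eq:one}\\
\sum_{B\in\G,\ W_B^-\subset E}r(B)^2&\le C\big(\gamma(E)+h\big)\,,\label{eq:inner}
\end{align}
and, for every finite set $T\subset\Z$,
\begin{equation}\label{eq:outer}
\sum_{B\in\G,\ \dist(a_B,T)\le3}r(B)^{5/2}\le C\,\#T\,\big(\gamma(E)+h\big)\,.
\end{equation}
\end{subequations}
\end{lemma}

\begin{proof}
For $b\in\R$ let
\[
\G(b):=\big\{B\in\G\colon W_B^-\subset E\ \text{ or }\ |a_B-b|\le\eps_1\sqrt{w_B}\big\}\,.
\]
We claim that
\begin{equation}\label{eq:Gb}
\sum_{B\in\G(b)}r(B)^2\le C\big(\gamma(E)+h\big)\,.
\end{equation}
By Vitali's lemma there is $\G'\subset\G(b)$ such that the balls $2B$, $B\in\G'$, are disjoint, and the balls $10B$, $B\in\G'$, cover all the balls of $\G(b)$. The balls of each $\G_k$ are disjoint, and $\Hd$-a.e.\ point lies in at most two of the sets $\partial^*E_k$. So \eqref{eq:goodarea} and \eqref{eq:upper} give
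\[
\sum_{B\in\G(b)}r(B)^2\le C\,\Hd\Big(K\cap\bigcup_{B\in\G(b)}B\Big)\le C\sum_{B\in\G'}r(B)^2\le C\sum_{B\in\G'}w_B^2\,.
\]
Let $v$ be as in \eqref{eq:reset} and let $B\in\G'$. We have $v=b$ in $W_B^+\cap E$ and $|v-b|\le2\eps_1\sqrt{w_B}$ in $W_B^-$. By \eqref{eq:slab} and \eqref{eq:side}, the rest of $W_B$ has measure at most $8\eps_1w_B^3\le\eps_0w_B^3$. So $v$ is almost constant in each of the disjoint balls $W_B$, $B\in\G'$. Lemma~\ref{le:clear} now gives \eqref{eq:Gb}.

Taking $b=a_B$ in \eqref{eq:Gb} we get \eqref{eq:one}, and any choice of $b$ gives \eqref{eq:inner}. To prove \eqref{eq:outer}, we integrate \eqref{eq:Gb} over $\{b\colon\dist(b,T)\le4\}$, a set of length at most $8\,\#T$. Each ball in \eqref{eq:outer} belongs to $\G(b)$ for all $b$ in a subinterval of length $2\eps_1\sqrt{w_B}\ge c\,r(B)^{1/2}$.
\end{proof}

\begin{remark}\label{rem:cover}
Balanced balls are found as follows. Let $E$ be free, let $A\subset E\cap B_{1/2}$ be measurable, and let $\overline r\le1/20$ be such that $|E\cap B_{\overline r}(y)|<\frac12|B_{\overline r}|$ for all $y\in A$. By continuity, every point of $A$ at which $E$ has density one is the centre of a balanced ball of radius less than $\overline r$. By Vitali's lemma there is a countable family of such balls for which the balls $4B$ are disjoint and the balls $20B$ cover almost all of $A$. The bad balls of this family satisfy
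\begin{equation}\label{eq:bad}
\sum_{B\text{ bad}}r(B)^2\le\gamma(E)/\eta\,.
\end{equation}
\end{remark}

For an integer $N\ge1$ and $R\le1$ we define
\[
V(N,R):=\min_{S\subset\Z,\ \#S\le N}\big|\{y\in B_R\colon\lfloor u(y)\rfloor\notin S\}\big|\,.
\]

\begin{proposition}\label{prop:few}
Let $\beta\in\{0,\frac14,\frac12,\frac34,\dots\}$ and $R_\beta:=4^{-4\beta}$. There is $C_\beta$, and for every $N\ge1$ there is $h(\beta,N)>0$, such that
\begin{equation}\label{eq:few}
V(N,R_\beta)\le C_\beta N^{-\beta}\qquad\text{for every }u\in\M(h(\beta,N))\,.
\end{equation}
\end{proposition}

\begin{proof}
The case $\beta=0$ is trivial. We assume the statement for $\beta$ and prove it for $\beta+\frac14$. In this proof the constants may depend on $\beta$. Let $R:=R_\beta$, let $M$ be an integer with $M>2(20/R)^3$, and set
\[
\vartheta:=\min\Big\{\frac\beta4,\frac12\Big\}\,,\qquad N:=\lceil M^\vartheta\rceil\le M\,,\qquad h:=\min\big\{h_1,\,h(\beta,N),\,h(\beta,M),\,M^{-1-\beta}\big\}\,.
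\]
Let $u\in\M(h)$. For $L\in\{N,M\}$ there is $S_L\subset\Z$ with $\#S_L\le L$ such that
\[
X_L:=\{y\in B_R\colon\lfloor u(y)\rfloor\notin S_L\}\qquad\text{satisfies}\qquad|X_L|\le CL^{-\beta}\,.
\]
We fix $\rho\in(R/2,R)$ such that $\Hd(X_L\cap\partial B_\rho)\le CL^{-\beta}$ for both values of $L$.

\smallskip
\paragraph{\bf Step 1. The gradient on $X_L$.}
We show that
\begin{equation}\label{eq:grad}
\int_{X_L\cap B_\rho}|\nabla u|\dx\le CL^{-\beta}\qquad\text{for }L\in\{N,M\}\,.
\end{equation}
For $\tau\in(0,1)$ define $\Phi\colon\R\to\R$ as follows. On $[k,k+1)$ with $k\in S_L$, $\Phi$ is the identity. If $k\notin S_L$, then $\Phi:=k$ on $[k,k+\tau]$ and $\Phi:=k+1$ on $(k+\tau,k+1)$. Thus $\Phi(0)=0$, and $\Phi$ is continuous except at the points $k+\tau$ with $k\notin S_L$.

Let $v:=\Phi(u)$ in $B_\rho$ and $v:=u$ elsewhere. For a.e.\ $\tau$ the sets $\{u>k+\tau\}$ have finite perimeter, and then $v$ is a competitor with $\nabla v=0$ a.e.\ in $X_L\cap B_\rho$. Moreover $v$ is continuous at every point of $\partial B_\rho\sm(K\cup X_L)$. Lemma~\ref{le:clear}, with the empty family, gives
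\[
\int_{X_L\cap B_\rho}|\nabla u|^2\dx\le\sum_{k\notin S_L}\Hd\big(\partial^*\{u>k+\tau\}\cap B_\rho\sm K\big)+\Hd(X_L\cap\partial B_\rho)+h\,.
\]
We integrate in $\tau$ and use the coarea formula in $B_\rho\sm K$. This yields
\[
\int_{X_L\cap B_\rho}|\nabla u|^2\dx\le\int_{X_L\cap B_\rho}|\nabla u|\dx+CL^{-\beta}\,.
\]
Since $2|\nabla u|-1\le|\nabla u|^2$, \eqref{eq:grad} follows.

\smallskip
\paragraph{\bf Step 2. A partition of $B_\rho$.}
By the coarea formula, for each $k\in\Z$ there is $t_k\in(k,k+1)$ such that $\{u>t_k\}$ has finite perimeter and
\[
\Hd\big(\partial^*\{u>t_k\}\cap B_\rho\sm K\big)\le\int_{B_\rho\cap\{k<u<k+1\}}|\nabla u|\dx\,.
\]
The sets $E_k:=B_\rho\cap\{t_k<u\le t_{k+1}\}$ form a partition of $B_\rho\sm K$, and only finitely many are nonempty. They are free for $k\ne-1$, because $t_{-1}<0<t_0$.

By continuity, $t_k\le u\le t_{k+1}$ on $\partial^*E_k\cap\partial B_\rho\sm K$. These subsets of $\partial B_\rho$ overlap at most twice, and they lie in $X_L$ if $k,k+1\notin S_L$. So \eqref{eq:grad} gives
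\begin{equation}\label{eq:costs}
\sum_{k\colon k,\,k+1\notin S_L}\Hd(\partial^*E_k\sm K)\le CL^{-\beta}\qquad\text{for }L\in\{N,M\}\,.
\end{equation}

Let $T_N:=S_N\cup(S_N-1)\cup\{-1\}$. We obtain $T_M$ from $T_N\cup S_M\cup(S_M-1)$ by adding, among the remaining indices, $M$ indices with the largest $\gamma(E_k)$ and then $M$ indices with the largest $|E_k|$. Then $\#T_N\le3N$ and $\#T_M\le7M$. The free sets
\[
E^M:=\bigcup_{k\notin T_M}E_k\ \subset\ E^N:=\bigcup_{k\notin T_N}E_k
\]
satisfy, by \eqref{eq:costs},
\begin{equation}\label{eq:costNM}
\gamma(E^N)\le CN^{-\beta}\,,\qquad\gamma(E^M)\le\sum_{k\notin T_M}\gamma(E_k)\le CM^{-\beta}\,.
\end{equation}
By the choice of the added indices we also have
\begin{equation}\label{eq:single}
\gamma(E_k)\le CM^{-1-\beta}\,,\qquad|E_k|\le\frac{|B_1|}M<\frac12|B_{R/20}|\qquad\text{for }k\notin T_M\,.
\end{equation}

\smallskip
\paragraph{\bf Step 3. The volume of $E^M$.}
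For every $k\notin T_M$ we apply Remark~\ref{rem:cover} to $E_k$, with $A=E_k\cap B_{R/4}$ and $\overline r=R/20$. Let $\mathcal B$ be the collection of all the balls so obtained. Then
\[
|E^M\cap B_{R/4}|\le C\sum_{B\in\mathcal B}r(B)^3\,.
\]
We bound the radius of a bad ball by \eqref{eq:bad}, and that of a good ball by \eqref{eq:one} applied to the single set $E=E_k$. By \eqref{eq:single} and the choice of $h$, this gives
\begin{equation}\label{eq:rmax}
r(B)\le r_*:=CM^{-(1+\beta)/2}\qquad\text{for all }B\in\mathcal B\,.
\end{equation}

Let $\mathcal B'$ consist of the bad balls and of the good balls with $W_B^-\subset E^N$. By \eqref{eq:bad}, by \eqref{eq:inner} with $E=E^N$, and by \eqref{eq:costNM},
\[
\sum_{B\in\mathcal B'}r(B)^2\le CN^{-\beta}\,.
\]
If $B\in\mathcal B\sm\mathcal B'$, then $W_B^-\subset2B\sm K\subset B_\rho\sm K$, so $W_B^-$ meets some $E_l$ with $l\in T_N$. As $l<u<l+2$ in $E_l$, we get $|a_B-l|\le3$. By \eqref{eq:outer} with $E=E^M$ and $T=T_N$,
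\[
\sum_{B\in\mathcal B\sm\mathcal B'}r(B)^{5/2}\le CNM^{-\beta}\,.
\]
Since $M^\vartheta\le N\le2M^\vartheta$, these two bounds and \eqref{eq:rmax} give
\begin{equation}\label{eq:exponents}
|E^M\cap B_{R/4}|\le Cr_*N^{-\beta}+Cr_*^{1/2}NM^{-\beta}\le CM^{-\frac{1+\beta}2-\vartheta\beta}+CM^{-\beta-\frac{1+\beta}4+\vartheta}\,.
\end{equation}

The last term is at most $CM^{-\beta-1/4}$, because $\vartheta\le\beta/4$. The same bound holds for the other term, because
\[
\frac{1+\beta}2+\vartheta\beta-\beta=
\begin{cases}
\frac14+\frac14(\beta-1)^2&\text{if }\beta\le2\,,\\[2pt]
\frac12&\text{if }\beta\ge2\,.
\end{cases}
\]
In $B_{R/4}\sm(K\cup E^M)$ we have $\lfloor u\rfloor\in T_M\cup(T_M+1)$. Therefore
\[
V(14M,R/4)\le CM^{-\beta-1/4}\,.
\]
This holds for every $M>2(20/R)^3$. Since $V(\cdot,R/4)$ is nonincreasing and bounded by $|B_1|$, \eqref{eq:few} follows for $\beta+\frac14$.
\end{proof}

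\begin{remark}\label{rem:dim}
The dimension matters in \eqref{eq:exponents}. In $\R^n$ one finds $r_*=CM^{-(1+\beta)/(n-1)}$, and the two decay exponents become
\[
\frac{1+\beta}{n-1}+\vartheta\beta\qquad\text{and}\qquad\beta+\frac{1+\beta}{2(n-1)}-\vartheta\,.
\]
For $n\ge4$ and $\beta=1$, no choice of $\vartheta$ makes both larger than $\beta$.
\end{remark}

\section{John domains and limit values for minimisers with Dirichlet condition}

We first show that from every point off $K$ one can double the distance to $K$, without travelling too far or passing too close to $K$. In Step 1 we close the small holes of $K$ by a level set, in the spirit of the jump transfer of Francfort and Larsen \cite{FL}.

\begin{proposition}\label{prop:escape}
There are $\sigma,\delta,h_*\in(0,1/20)$ with the following property. If $u\in\M(h_*)$ and $d(0)=\sigma$, there is a path in $B_{1/2}\cap\{d>\delta\}$ that joins $0$ to a point where $d\ge2\sigma$.
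\end{proposition}

\begin{proof}
Let $R:=R_{52}$ be as in Proposition~\ref{prop:few}. For a small $\sigma$, to be fixed at the end, we set
\[
\eps:=\sigma^6\,,\qquad N:=\lceil\sigma^{-1/4}\rceil\,,\qquad\delta:=5\eps s_\eps\,,\qquad h_*:=\min\{h_1,\,h_\eps,\,h(52,N),\,\sigma^3\}\,.
\]
The constants $C$ and $c$ below do not depend on $\sigma$. Let $u\in\M(h_*)$ with $d(0)=\sigma$, and assume by contradiction that there is no such path.

Let $s$ and $Z$ be given by Proposition~\ref{prop:flat}, and let $\kappa:=16\eps s$. Then $3\delta<\kappa<\sigma/2$. Let $U$ be the connected component of $B_{1/2}\cap\{d>\kappa\}$ that contains $0$. We have
\begin{equation}\label{eq:U}
B_{\sigma/2}\subset U\subset\{d<2\sigma\}\,,\qquad U\cap D\cap B_{1/4}=\emptyset\,.
\end{equation}
Only the last assertion needs a proof. If $y\in U\cap D\cap B_{1/4}$, then \eqref{eq:cone} gives
\[
d(y-te_3)\ge\max\{\kappa-t,\,t/\sqrt2\}>\kappa/3\qquad\text{for }0\le t\le1/4\,.
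\]
This segment lies in $B_{1/2}\cap\{d>\delta\}$ and ends at a point where $d>2\sigma$, against our assumption.

\smallskip
\paragraph{\bf Step 1. A free set close to $U$.}
Let
\[
Y:=\big((B_{1/2}\cap\{d>\kappa\})\sm U\big)\cup(D\sm K)\,,
\]
and for $y\in B_1\sm K$ define
\[
\phi(y):=\min\Big\{1,\ \inf_{z\in Y}\Big(\frac{2|y-z|}s+\frac{|u(y)-u(z)|}{\eps_0\sqrt s}\Big)\Big\}\,.
\]
This is a Lipschitz function of $(y,u(y))$. Hence $\phi\in H^1(B_1\sm K)$, $\phi\in SBV(B_1)$ by (F1), and
\begin{equation}\label{eq:gradphi}
|\nabla\phi|\le\frac2s+\frac{|\nabla u|}{\eps_0\sqrt s}\,.
\end{equation}
Clearly $\phi=0$ on $Y$. We claim that
\begin{equation}\label{eq:phi1}
\phi=1\quad\text{on }(U\cap B_R)\sm Z\,.
\end{equation}

Suppose that $y\in(U\cap B_R)\sm Z$ and $\phi(y)<1$. Then there is $z\in Y$ with $|y-z|<s/2$ and $|u(y)-u(z)|<\eps_0\sqrt s$. If $z\in D$, we have $|D\cap B_{s/4}(z)|\ge cs^3$ by \eqref{eq:cone}, while $|\{d\le\kappa\}\cap B_{s/4}(z)|\le C\eps s^3$ by \eqref{eq:mink}. In this case we replace $z$ by a point of $D\cap B_{s/4}(z)$ where $d>\kappa$. This does not change the value $u(z)=0$, and the new point is not in $U$ by \eqref{eq:U}. So in all cases we have a point $z$ with
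\[
z\notin U\,,\qquad d(z)>\kappa\,,\qquad|y-z|<\tfrac34s\,,\qquad|u(y)-u(z)|<\eps_0\sqrt s\,.
\]

If $d(y)\ge s$, then $d>s/4>\kappa$ on the segment $[y,z]$, so $z\in U$, which is false. Hence there is $x\in K\cap B_s(y)$, and $W:=B_{8s}(x)$ is an $\eps$-window by \eqref{eq:flat}. The points $y$ and $z$ lie in $B_{2s}(x)$. They lie in $W^+\cup W^-$, because $d\le16\eps s=\kappa$ in the rest of $W$. By \eqref{eq:jump} they lie in the same side, say $W^+$.

Consider the polygonal path with vertices $y$, $y+s\nu$, $z+s\nu$, $z$. It lies in $B_{3s}(x)$, so its distance from $K\sm W$ is at least $5s$. Moving from $y$ or $z$ in the direction $\nu$ increases the distance from every point of $K\cap W$. The middle segment has distance at least $s$ from $K\cap W$. So $d>\kappa$ along the path, and again $z\in U$. This contradiction proves \eqref{eq:phi1}.

It follows that $B_R\cap\{0<\phi<1\}$ is contained in $Z\cup\{d\le\kappa\}$. By \eqref{eq:mink} it has measure at most $C\eps s$. By \eqref{eq:gradphi}, H\"older's inequality and \eqref{eq:upper},
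\[
\int_{B_R\sm K}|\nabla\phi|\dx\le C\eps+C\sqrt\eps\le C\sigma^3\,.
\]
By the coarea formula there is $t\in(0,1)$ such that $E':=\{\phi>t\}$ has finite perimeter and $\Hd(\partial^*E'\cap B_R\sm K)\le C\sigma^3$. Since $\phi=0$ on $Y$, \eqref{eq:U} and \eqref{eq:phi1} give
\[
B_{\sigma/2}\sm Z\subset E'\cap B_R\subset\{d<2\sigma\}\sm D\,.
\]

Let $m(\rho):=|E'\cap B_\rho|$. As $|Z|\le\eps^2$, we have $\sigma^3/2\le m(R/4)\le m(R/2)\le|B_1|$. So $m'(\rho)\le C|\log\sigma|\,m(\rho)$ on a subset of $(R/4,R/2)$ of positive measure. Moreover, for a.e.\ $\rho<R$ we have $\gamma(E'\cap B_\rho)\le m'(\rho)+C\sigma^3$. We thus find a free set $E:=E'\cap B_\rho$ with
\begin{equation}\label{eq:E}
E\subset B_{R/2}\cap\{d<2\sigma\}\,,\qquad|E|\ge\sigma^3/2\,,\qquad\gamma(E)+h_*\le C|\log\sigma|\,|E|\,.
\end{equation}

\smallskip
\paragraph{\bf Step 2. The volume of $E$.}
By \eqref{eq:mink} and \eqref{eq:E}, Remark~\ref{rem:cover} applies with $A=E$ and $\overline r=C_0\sigma$, for a suitable constant $C_0$. We divide the resulting balls into three groups.

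The bad balls satisfy, by \eqref{eq:bad},
\[
\sum r(B)^3\le C\sigma\gamma(E)\le C\sigma|\log\sigma|\,|E|\,.
\]

Every good ball meets $K$, by \eqref{eq:goodarea}. So if $B$ is good and $r(B)\le\sigma^4$, then $20B\subset\{d\le21\sigma^4\}$. By \eqref{eq:mink}, the part of $E$ covered by these balls $20B$ has measure at most $C\sigma^4\le C\sigma|E|$.

Finally, let $B$ be good with $r(B)>\sigma^4$. For $\sigma$ small, $W_B^-\subset B_R$ and
\[
|W_B^-|\ge c\sigma^{12}>C_{52}\,\sigma^{13}\ge V(N,R)\,,
\]
by Proposition~\ref{prop:few}. Let $T\subset\Z$, $\#T\le N$, attain the minimum in $V(N,R)$. Then $W_B^-$ contains a point where $\lfloor u\rfloor\in T$, so $\dist(a_B,T)\le2$. By \eqref{eq:outer} and \eqref{eq:E}, the balls of this group satisfy
\[
\sum r(B)^3\le C\sigma^{1/2}N\big(\gamma(E)+h_*\big)\le C\sigma^{1/4}|\log\sigma|\,|E|\,.
\]

Since the balls $20B$ cover almost all of $E$, we obtain $|E|\le C\sigma^{1/4}|\log\sigma|\,|E|$. As $|E|>0$, this is a contradiction once $\sigma$ is fixed small enough.
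\end{proof}

We can now prove the main result.

\begin{theorem}\label{teo:main}
Let $\Omega\subset\Omega'\subset\R^3$ with $\dod$ of class $C^1$, possibly empty, and let $u$ be a quasi-minimiser with singular set $K$. For every compact set $H\subset\Omega'$ there are $r_0>0$ and $\Lambda\ge1$ with the following property. For all $x\in H$ and $r\le r_0$ there are open sets $G_1,\dots,G_m$, with $m\le\Lambda$, such that
\begin{itemize}
\item[1.] $B_r(x)\sm K\subset\bigcup_iG_i\subset B_{2r}(x)\sm K$;
\item[2.] each $G_i$ is a $\Lambda$-John domain, with a centre $z_i$ such that $B_{r/\Lambda}(z_i)\subset G_i$;
\item[3.] $\osc_{G_i}u\le\Lambda\sqrt r$ for each $i$.
\end{itemize}
The constant $\Lambda$ depends only on the constant $\theta_0$ of Theorem~\ref{teo:dlb} for a compact neighbourhood of $H$.
\end{theorem}

\begin{proof}
By Definition~\ref{def:qm}, Theorem~\ref{teo:dlb} and the regularity of $\dod$, there is $r_0$ such that, for $x\in H$, the rescaling of $u$ from any ball contained in $B_{3r_0}(x)$ belongs to $\M(h_*)$. Fix $x\in H$ and $r\le r_0$, and let $d:=\dist(\cdot,K)$.

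\smallskip
\paragraph{\bf Step 1. Doubling the distance.}
Let $y\in B_{2r}(x)$ with $0<d(y)\le\sigma r$. We apply Proposition~\ref{prop:escape} in the ball of centre $y$ and radius $d(y)/\sigma$. The resulting path stays at distance at least $d(y)/(2\sigma)>2d(y)$ from the part of $K$ outside this ball. So, after stopping it at the right time, it joins $y$ to a point $y'$ with $d(y')=2d(y)$, and $d\ge\delta d(y)$ along it.

A maximal $\frac18\delta d(y)$-separated subset of the path has at most $C$ points. Join by a segment any two of these points at distance at most $\frac14\delta d(y)$. The resulting graph is connected, because the path is. Hence $y$ is joined to $y'$ by a polygonal curve with
\begin{equation}\label{eq:step}
\text{length at most }C_1d(y)\,,\qquad d\ge\tfrac12\delta d(y)\text{ along the curve}\,,
\end{equation}
for a constant $C_1\ge1$.

\smallskip
\paragraph{\bf Step 2. Construction of the domains.}
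Let $\tau:=\min\{\sigma,1/(8C_1)\}$. Let $z_1,\dots,z_m$ be a maximal $\frac12\tau r$-separated subset of $B_{5r/4}(x)\cap\{d\ge\tau r\}$. Then $m\le C$.

Given $y\in B_r(x)\sm K$, we repeat Step 1 until we reach a point where $d\ge\tau r$; no step is needed if $d(y)\ge\tau r$. The distance from $K$ doubles at each step, so the total length is at most $2C_1\tau r\le r/4$. We then add a segment of length at most $\tau r/2$ to reach one of the points $z_i$. This gives a curve $\zeta_y\colon[0,\ell_y]\to B_{5r/4}(x)$, parametrised by arc length, with $\ell_y\le r/2$.

Set $\varrho:=\frac12\min\{d,r/2\}$. On the piece of $\zeta_y$ that starts at distance $2^kd(y)$ from $K$, \eqref{eq:step} gives $t\le C_12^{k+1}d(y)$ and $d(\zeta_y(t))\ge\delta2^{k-1}d(y)$. On the last segment $d\ge\tau r/2$. Hence there is $c_1\in(0,1)$ such that
\begin{equation}\label{eq:carrot}
\varrho(\zeta_y(t))\ge c_1t\qquad\text{for all }t\in[0,\ell_y]\,.
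\end{equation}
Let $G_i$ be the union of the balls $B_{\varrho(p)}(p)$, where $p$ ranges over all the curves $\zeta_y$ that end at $z_i$. We discard the empty sets $G_i$. Property 1 is clear, and $B_{\tau r/2}(z_i)\subset G_i$.

Let $q\in B_{\varrho(p)}(p)$, with $p=\zeta_y(t)$. We join $q$ to $p$ by a segment and then follow $\zeta_y$ to $z_i$. Along the segment, the distance from $\partial G_i$ is at least the length travelled. At the point $p'=\zeta_y(t')$, $t'\ge t$, the length travelled is at most
\[
\varrho(p)+(t'-t)\le\varrho(p')+2(t'-t)\le(1+2/c_1)\,\varrho(p')\le(1+2/c_1)\dist(p',\partial G_i)\,.
\]
Here we used \eqref{eq:carrot} and the fact that $\varrho$ is $1$-Lipschitz. This proves property 2.

\smallskip
\paragraph{\bf Step 3. The oscillation.}
Let $t_k:=(1-c_1/2)^k\ell_y$ for $k\ge0$. The arc $\zeta_y([t_{k+1},t_k])$ lies in $B_{c_1t_k}(\zeta_y(t_k))$. By \eqref{eq:carrot} and \eqref{eq:holder}, the oscillation of $u$ on this ball is at most $C\sqrt{t_k}$. Summing over $k$ and using the continuity of $u$ at $y$, we get $|u-u(z_i)|\le C\sqrt r$ along every curve $\zeta_y$ that ends at $z_i$. By \eqref{eq:holder} again, the oscillation of $u$ on each ball $B_{\varrho(p)}(p)$ is at most $C\sqrt r$. This proves property 3.
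\end{proof}

For $x\in\Omega'$ we denote the set of \emph{limit values} of $u$ at $x$ by
\[
\mathcal L(u,x):=\big\{a\in\R\colon u(y_j)\to a\text{ for some sequence }y_j\to x,\ y_j\in\Omega'\sm K\big\}\,.
\]

\begin{corollary}\label{cor:main}
In dimension three, let $u$ be a quasi-minimiser, a minimiser of \eqref{MS}, or a bounded solution to \eqref{eq:Dir}. For every compact set $H\subset\Omega'$ there are $r_0>0$ and $\Lambda\ge1$ such that, for all $x\in H$ and $r\le r_0$:
\begin{itemize}
\item[1.] $\#\mathcal L(u,x)\le\Lambda$;
\item[2.] at most $\Lambda$ connected components of $B_{2r}(x)\sm K$ meet $B_r(x)$, and each of them contains a ball of radius $r/\Lambda$;
\item[3.] $\osc_\Gamma u\le\Lambda^2\sqrt r$ for every connected set $\Gamma\subset B_r(x)\sm K$.
\end{itemize}
For minimisers of \eqref{MS}, $\Lambda$ is an absolute constant.
\end{corollary}

\begin{proof}
The conclusion of Theorem~\ref{teo:main} holds in all three cases. For \eqref{eq:Dir} we apply it to $u-u_0$, and we use that $u_0$ has oscillation at most $\sqrt r$ in $B_{2r}(x)$ for small $r$.

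Assertion 2 follows because each $G_i$ is connected and contains a ball of radius $r/\Lambda$. By properties 1 and 3 of the theorem, $u(B_r(x)\sm K)$ is covered by at most $\Lambda$ closed intervals of length $\Lambda\sqrt r$. These intervals cover the interval $u(\Gamma)$, which gives assertion 3. They also cover $\mathcal L(u,x)$ for every $r\le r_0$, and letting $r\to0$ we get assertion 1. The last statement follows from the last statement of Theorem~\ref{teo:dlb}.
\end{proof}

\end{document}
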